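\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\W}{\mathbf W}
\newcommand{\oo}{\mathfrak o}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\X}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
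\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{facts}[thm]{Facts}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Abelian Local Uniformization of Rigid-Analytic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen Zavyalov's altered local uniformization theorem. Let $X$ be a smooth, quasi-compact and quasi-separated rigid space of dimension $d$ over a field $K$ of residue characteristic $p$. We show that, after a finite Galois extension of $K$, it is covered by finitely many affinoids $Y_i/G_i$, where $G_i$ is an abelian $p$-group acting freely on $Y_i$, and $Y_i$ has an equivariant strictly semistable model. The groups are elementary abelian if $K$ has characteristic $p$. If $p=0$ or $p>(d+2)!-d!$, they can be taken to be trivial, so Temkin's local uniformization conjecture holds in this range.
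\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical Overview}

Let $X$ be a smooth, quasi-compact and quasi-separated rigid space over a complete non-archimedean field $K$ of residue characteristic $p$. The local uniformization conjecture \cite[Conjecture 3.1.17]{T4} predicts that, after a finite extension of $K$, finitely many opens with semistable models cover $X$. The cases recorded as known in \cite{T4} are curves and $p=0$.

U.~Hartl \cite{Hartl} for discretely valued $K$, and M.~Temkin \cite{T3} in general, proved the conjecture with \'etale coverings in place of open ones. B.~Zavyalov \cite[Theorem 7.1]{Z} showed that the members of the covering can be chosen to be torsors over opens of $X$. His theorem does not restrict the finite groups that occur. They act on a successive semistable curve fibration. A polystable model appears only after a further modification, which is not claimed to be equivariant.

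Some control of alterations is known for schemes. The degree can be made a power of $p$ if one gives up the Galois property \cite[Theorem 5.2.19]{ALPT}. A valuation can be uniformized in some Galois extension \cite{KK2}, and in characteristic $p$ in a purely inseparable one \cite{T2}. The report \cite{PS} contains a contribution of A.~Perry and S.~Schreieder on resolution in large characteristic. We know it only by its title, so Sections~\ref{sec-proj} and~\ref{sec-large} may overlap with it in method.

\subsection{Main results}

Our main theorem holds in every residue characteristic.

\begin{thm}\label{thmA} Let $\X$ be a quasi-compact admissible formal $\OO_K$-scheme with smooth generic fiber $X$, and suppose $p>0$. Then there are a finite Galois extension $K'/K$, finitely many affine admissible formal $\OO_{K'}$-schemes $\X'_i$ with actions of finite groups $G_i$, and $G_i$-invariant morphisms $g_i\colon\X'_i\to\X_{\OO_{K'}}$, such that:
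\begin{itemize}
\item The generic fiber of $\X'_i$ is a $G_i$-torsor over an affinoid open $U_i\subset X_{K'}$, and the $U_i$ cover $X_{K'}$.
\item Each $G_i$ is an \emph{abelian $p$-group}. It is \emph{elementary abelian} if $K$ has characteristic $p$.
\item Each $\X'_i$ is itself \emph{strictly semistable}. More precisely, it is \'etale over
\[
\Spf\OO_{K'}\langle T_0,\dots,T_n\rangle/(T_0\cdots T_m-a)
\]
for some $m\le n$ and $0\ne a\in\m_{K'}$.
\item If $K$ is discretely valued, $a$ can be taken to be a uniformizer.
\end{itemize}
\end{thm}

The displayed formal scheme is a successive semistable curve fibration: forget the $T_j$ with $j>m$, then repeatedly replace $T_0,T_1$ by their product. So Theorem~\ref{thmA} implies \cite[Theorem 7.1]{Z}, with no second field extension and no second modification. For large $p$ we also remove the groups.

\begin{thm}\label{thmB} Suppose that $\dim X\le d$, and that $p=0$ or $p>(d+2)!-d!$. Then the conclusion of Theorem~\ref{thmA} holds with all $G_i$ trivial. Thus $X_{K'}$ has a finite \emph{open} covering by affinoids with strictly semistable models.
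\end{thm}

\begin{rmk} We do not prove the full conjecture. For $d\geq 2$ and $0<p\le(d+2)!-d!$ we cannot remove the groups $G_i$ or bound their orders. We also do not claim that the family $(\X'_i/G_i)$ is a composition of Zariski coverings and rig-isomorphisms in the sense of \cite[Theorem 1.4]{Z}.
\end{rmk}

\subsection{Ideas of the proofs}

Both theorems are proved one adic point at a time.
\begin{itemize}
\item Near a non-Abhyankar point we fiber $X$ by forms of the disc. That such forms split over deeply ramified fields is Temkin's idea \cite{T1,T2}. We use that an abelian pro-$p$ extension is already deeply ramified, and we split the form equivariantly. The group then grows only by abelian direct factors.
\item At an Abhyankar point we uniformize the valuation on the residue field and lift. This is an equivariant form of induction on the height, for which see \cite{T4}. The residual problem is the same theorem over $k(\!(\pi)\!)$ in smaller dimension.
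\item For Theorem~\ref{thmB} we find a projection whose local degree and branch divisor are bounded in terms of $d$. The model is Mumford's bound for the multiplicities of Chow semistable varieties \cite{Mum}, and the computation uses the extreme terms of resultants as in \cite{GKZ}. We finish by Jung's method.
\end{itemize}

\section{Terminology}

\begin{setup}\label{setup} Let $k$ be an algebraically closed field of characteristic $p$. We consider two cases, the second being auxiliary.
\begin{itemize}
\item[(I)] $\ell=C$ is a complete algebraically closed non-archimedean field, with valuation ring $\oo$, residue field $k$ and pseudo-uniformizer $\pi$.
\item[(II)] $p>0$, $\ell=k(\!(\pi)\!)$ and $C=\oo=k$.
\end{itemize}
\end{setup}

In Sections 2--5 we use separated Berkovich spaces over $\ell$. Smooth and \'etale morphisms have no boundary, and affinoids are strict.

\begin{defn} A \emph{valued point} of a smooth space $X$ is a pair $(x,V)$, where $x\in X$ and $\ell^\circ\subset V\subset\HH(x)^\circ$ is a valuation ring of $\HH(x)$ with residue field $k$. A \emph{basic neighborhood} of it is a set
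\[
W\{f\}=\{|f_1|\le1,\dots,|f_s|\le1\}\subset W,
\]
where $W$ is an affinoid with $x$ in its interior, $f_j\in\OO(W)^\times$ and $f_j(x)\in V$.
\end{defn}

Valued points are points of the adic space, and basic neighborhoods are cofinal among their neighborhoods. Let $\delta(x)$ be the sum of the residual transcendence degree and the rational rank of $\HH(x)/\ell$. Then $\delta(x)\le\dim_xX$.

\begin{facts}\label{facts}\leavevmode
\begin{enumerate}
\item\label{germ} Finite \'etale covers of the germ $(X,x)$ are equivalent to finite \'etale $\HH(x)$-algebras \cite[Theorem 3.4.1]{Ber}. Consequently, if an \'etale map is injective on a compact set $Z$ and preserves the fields $\HH(z)$ for $z\in Z$, it is an open immersion near $Z$.
\item\label{purity} Let $E$ be a henselian rank-$1$ valued field with perfectoid completion. Its algebraic extensions have the same property. If $L/E$ is finite Galois and $\eps>0$, there are $e,a_i,b_i\in L$ of absolute value $\le1+\eps$ with $\Tr(e)=1$ and $\sum_ia_i\sigma(b_i)=\delta_{\sigma,1}$ for all $\sigma\in\Gal(L/E)$. This is almost purity for fields \cite[\S6.6]{GR}.
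\item\label{h90} If a $p$-group $\Gamma$ acts on a field $\kappa$ of characteristic $p$, then $H^1(\Gamma,\kappa^\times)=0$. This follows from Hilbert 90, since the kernel of the action has no non-trivial character with values in $\kappa^\times$.
\end{enumerate}
\end{facts}

Let $M=C^\times t_1^{\Z}\cdots t_n^{\Z}$ be the group of monomials in $n$ variables. Let $v$ be a homomorphism from $M$ to an ordered group that extends the valuation of $C$. In case (I) assume that $v(C^\times)$ is cofinal in $v(M)$. Put $M^+=\{v\ge0\}$, and let $\oo[M^+]\subset C[t^{\pm1}]$ be its $\oo$-span. This ring is normal, being the intersection of $C[t^{\pm1}]$ with a Gauss valuation ring.

\begin{lemma}\label{toric} The ring $\oo[M^+]$ is a filtered union of subrings of the form
\begin{align*}
&\oo[\tau_0,\dots,\tau_m,\tau_{m+1}^{\pm1},\dots,\tau_n^{\pm1}]/(\tau_0\cdots\tau_m-a)&&\text{in case (I)},\\
&k[\tau_1,\dots,\tau_m,\tau_{m+1}^{\pm1},\dots,\tau_n^{\pm1}]&&\text{in case (II)}.
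\end{align*}
Here $\tau_1,\dots,\tau_n$ is a basis of $M/C^\times$, and $v(\tau_j)>0$ for $j\le m$. If $v(M)$ has a least positive element, it is one of the $v(\tau_j)$.
\end{lemma}
\begin{proof}
As $v(C^\times)$ is divisible, $v(M)/v(C^\times)$ is free of some rank $m$. Let $\tau_{m+1},\dots,\tau_n$ be a basis of $\ker(v)/\oo^\times$. Perron's lemma says that finitely many non-negative elements of a finitely generated ordered group are non-negative integral combinations of some positive basis \cite[\S4]{KK1}. This settles case (II).

In case (I), fix finitely many positive elements of $v(M)$. Apply Perron's lemma to those in the subgroup of infinitesimals, and get a basis $\gamma_1,\dots,\gamma_r$ of that subgroup. Extend it to a basis $\gamma_1,\dots,\gamma_m$ modulo $v(C^\times)$. Given a small $\eta>0$, shift the $\gamma_j$ with $j>r$ by constants so that $0<\gamma_j<\eta$. Choose $a\in C$ with $m\eta<v(a)<(m+1)\eta$ and put $\gamma_0=v(a)-\sum_{j\geq 1}\gamma_j$. Each of the remaining given elements has the form
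\[
c+\sum_{j\geq 1} n_j\gamma_j=(c-Nv(a))+N\gamma_0+\sum_{j\geq 1}(n_j+N)\gamma_j ,
\]
with $c\in v(C^\times)$ and $N=\max|n_j|$. The $n_j$ do not depend on $\eta$, and $c$ stays bounded away from $0$. So all coefficients on the right are non-negative for small $\eta$. Take $\tau_j$ of value $\gamma_j$, with $\tau_0\cdots\tau_m=a$. For the last assertion, include the least positive element among the given ones.
\end{proof}

\section{Equivariant Uniformization of Valued Points}

In Sections 3--5 we assume $p>0$.

\begin{defn} A finite abelian $p$-group is \emph{admissible} if it is elementary abelian or $\ell$ has characteristic $0$. A reduced affinoid $Y$ with an action of a finite group $\Gamma$ is \emph{good} if the following holds.
\begin{itemize}
\item[(I)] $\Spf\OO(Y)^\circ$ is \'etale over $\Spf\oo\langle T_0,\dots,T_n\rangle/(T_0\cdots T_m-a)$ with $0<|a|<1$, and the ideals $T_j\OO(Y)^\circ$ for $j\le m$ are $\Gamma$-stable.
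\item[(II)] $\OO(Y)^\circ$ is regular, and the zero set of $\pi$ is a union of $\Gamma$-stable regular divisors meeting transversally.
\end{itemize}
\end{defn}

The product of a good $Y$ with a closed unit disc is good, for any action over the given one. If $\Gamma\subset\Gamma_1$, the disjoint union of translates $\Gamma_1\times^\Gamma Y$ is good for $\Gamma_1$.

\begin{thm}\label{local} Let $X$ be smooth of dimension $d$ over $\ell$, let $X'\to X$ be a torsor under a finite $p$-group $\Gamma$, and let $W\{f\}$ be a basic neighborhood of $(x,V)$. Then there are a rational subdomain $U\subset W\{f\}$ containing $(x,V)$, an admissible group $H$ and an $H$-torsor $P\to U$, such that $X'\times_XP$ is good for $\Gamma\times H$.
\end{thm}

We may always replace $W$ by a rational neighborhood of $x$ in $W$. Passing to a component of $X'$ and its stabilizer, we may therefore assume that $x$ has a single preimage $x'$.

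The proof is by induction and ends in Section~\ref{sec-abh}. It uses the following algebraic form of case (II).

\begin{prop}\label{alg} Assume Theorem~\ref{local} in case (II) and dimension $e-1\ge0$. Let $A_0$ be a smooth $k$-domain of dimension $e$, and let $A$ be a torsor over it under a $p$-group $\Gamma$. Let $V\supset k$ be a valuation ring of $\Frac A_0$ with residue field $k$, and let $f_1,\dots,f_s\in V\setminus\{0\}$. Then there are a non-zero localization $A_0[1/g]$, a torsor $P$ over it under an elementary abelian $p$-group $H$, and a $\Gamma\times H$-stable subring $R\subset B=A\otimes_{A_0}P$, such that:
\begin{itemize}
\item $R$ is \'etale over $k[z_1,\dots,z_e]$;
\item for some $r\ge1$ we have $B=R[1/z_1\cdots z_r]$, and the ideals $z_1R,\dots,z_rR$ are stable;
\item $R$ contains the $f_j$ and is integral over a subring of $V$.
\end{itemize}
\end{prop}
\begin{proof}
Let $|\cdot|$ be the rank-$1$ coarsening of $V$. Choose $\pi\in\Frac A_0$ with $|\pi|<1$ that is not a $p$-th power. After localizing, $A_0$ is smooth over $k[\pi^{\pm1}]$ and the $f_j$ are units. Then $V$ defines a valued point of $X=(\Spec A_0\otimes_{k[\pi]}\ell)^{\an}$. Define $W$ by bounding generators of $A_0$ by $|\pi|^{-N}$, with $N$ large. Theorem~\ref{local} gives $U$, $H$ and a torsor over $U$.

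The functions defining the rational domain $U$ can be taken in $A_0$. So $U$ is the generic fiber of the $\pi$-adic completion of a finitely generated normal $k$-algebra $R_0\subset V$ containing the $f_j$, with $R_0[1/\pi]=A_0[1/g]$. The torsor is given by equations $y_i^p-y_i=a_i$, and it does not change when the $a_i$ are slightly perturbed. Hence it comes from a torsor $P$ over $A_0[1/g]$.

Let $R$ be the normalization of $R_0$ in $B$. By excellence its $\pi$-adic completion is normal, so it is the ring of power-bounded functions on the good affinoid. The center $\mathfrak n$ of $V$ on $R_0$ is a closed point containing $\pi$. The points of $\Spec R$ over it form one orbit. Near this orbit $R$ is smooth, and $\{\pi=0\}$ consists of $r\geq1$ stable transversal divisors, each passing through the whole orbit. In the semi-local ring choose equations $z_1,\dots,z_r$ for them. Complete these to \'etale coordinates by the Chinese remainder theorem, and invert a suitable element of $R_0\setminus\mathfrak n$.
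\end{proof}

\section{Uniformization at Non-Abhyankar Points}

\begin{lemma}\label{deep} Let $E_0$ be finite over the completed residue field of a point of $\A^n_\ell$. Then some union $E_\infty$ of Galois extensions of $E_0$ with admissible groups is a field with perfectoid completion.
\end{lemma}
\begin{proof}
In characteristic $0$, make an affine change so that the coordinates have absolute value $1$ at the point, and adjoin all their $p$-power roots. The completion is finite over a completed residue field of the perfectoid torus, which is perfectoid \cite[Corollary 6.7]{Sch}.

In characteristic $p$, take the maximal elementary abelian $p$-extension. For $a\in E_0$, $\eta\in\ell^\times$ and $q=p^j$, it contains the roots of $y^q-\eta^{q-1}y=a$. These tend to $a^{1/q}$ as $\eta\to0$. So the completion contains the perfection of $E_0$, and is therefore perfect.
\end{proof}

\begin{prop}\label{terminal} Theorem~\ref{local} holds at points with $\delta(x)<d$, provided that it holds over $\ell$ in dimension $d-1$.
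\end{prop}
\begin{proof}
\emph{Step 1. A curve fibration.} Take \'etale coordinates $t_i$ at $x$. Take functions $g_1,\dots,g_{\delta(x)}$ whose residues and values realize $\delta(x)$, and put $g_i=0$ for the other $i$. For a general small $\lambda\in\ell$, the $g_i+\lambda t_i$ are \'etale coordinates. After shrinking $X$, the first $d-1$ of them define a smooth map $X\to S=\A^{d-1}$. Let $s$ be the image of $x$, let $E=\HH(s)$, and let $\ov E$ be its completed algebraic closure.

The group $\mathcal G=\Gamma\times\Gal(E^{\mathrm{sep}}/E)$ acts on the smooth curve $\mathcal C=X'_s\otimes\ov E$, with quotient $X_s$. Fix $\xi\in\mathcal C$ over $x$. As $\delta(s)=\delta(x)$, it has type $1$ or $4$. By the semistable reduction theorem for curves, $\xi$ has a basis of neighborhoods $D=\{|z|<1\}$, where $z$ is a coordinate on a closed disc in $\mathcal C$. We may take this disc and $z$ to be defined over a finite separable extension of $E$.

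Such a $D$ has finitely many $\mathcal G$-translates, and distinct ones are disjoint. Indeed, nested translates are equal. Two that meet without being nested contain each other's boundary points. Their union would be compact and open, which is impossible on a curve \'etale over $\A^1$.

\smallskip
\emph{Step 2. A form of the disc.} Using one such disc, shrink $W$ so that its preimage $\ov W\subset\mathcal C$ lies in a finite disjoint union of closed discs. Any finite union of closed discs in $\ov W$ is then cut out of $\ov W$ by inequalities $|g|\le1$. Suppose the union is $\mathcal G$-stable. Take the $g$ over a finite Galois extension and replace them by the coefficients of their characteristic polynomials. This shows:
\begin{equation}\label{weier}
\text{the image of such a union is a Weierstrass domain in }W_s.
\end{equation}

Now choose a smaller $D\ni\xi$ lying over the interior of $W$. Its stabilizer $\mathcal G_D$ surjects onto $\Gamma$, because $\Gamma$ fixes $x'$. Let $E'$ be the fixed field of $\mathcal G_D\cap\Gal(E^{\mathrm{sep}}/E)$. The image $\cD'\subset X'_s$ of $D$ is an $E'$-curve with $\cD'\otimes_{E'}\ov E=D$. The group $\Gamma$ acts on $\cD'$ and on $E'$; put $E_0=E'^{\,\Gamma}$. The coordinate $z$ is defined over a finite Galois extension $L/E'$.

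The orbit $\mathcal G_D\xi$ is compact, so it lies in $D_r=\{|z|\le r\}$ for some $0<r<1$. Automorphisms of $D$ preserve radii. Hence $D_\rho$ is $\mathcal G_D$-stable for $r\le\rho<1$.

\smallskip
\emph{Step 3. We split the form.} Choose $\eps>0$ with $(1+\eps)^3r<1$. Take $E_\infty/E_0$ from Lemma~\ref{deep}, and apply Facts~\ref{facts}(\ref{purity}) to $LE_\infty/E'E_\infty$. The resulting $e,a_i,b_i$ work already for $LE_1/E''$, where $E''=E'E_1$ and $E_1/E_0$ is finite Galois with an admissible group $H_1$.

The functions $w_i=\Tr(b_iz)$ on $\cD''=\cD'\otimes_{E'}E''$ satisfy $|w_i|\le1+\eps$ and $\sum a_iw_i=z$. So one of them, say $w$, has a linear coefficient $\beta$ with $|\beta|\ge(1+\eps)^{-1}$ as a series in $z$. It is an open immersion on $\{|z|<(1+\eps)^{-2}\}$, where it multiplies distances by $|\beta|$.

The $E''$-conjugates of $w(0)$ lie in $w(D_r)$. Therefore $c=\Tr(e\,w(0))\in E''$ satisfies $|c-w(0)|\le(1+\eps)|\beta|r$. Enlarging $E_1$, choose $\lambda\in E''$ with $|\lambda|=|\beta|\rho$ and $(1+\eps)r<\rho<(1+\eps)^{-2}$. Replace $w$ by $(w-c)/\lambda$. Then $w$ maps $D_\rho$ isomorphically onto the closed unit disc, and maps $D_r$ into the open one. It is still a coordinate on $D_{\rho'}$ for some $\rho'>\rho$ in $|\ov E^\times|$.

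The group $\Gamma''=\Gamma\times_{\Gal(E'/E_0)}\Gal(E''/E_0)\subset\Gamma\times H_1$ acts on $\cD''$. It preserves the images of $D_r$, $D_\rho$ and $D_{\rho'}$. So for $\gamma\in\Gamma''$ we have $\gamma w=\sum_{n\geq 0} \alpha_n(\gamma)w^n$, with $|\alpha_1|=1$ and $|\alpha_n|<1$ for $n\ne1$. The residues of the $\alpha_1(\gamma)$ form a cocycle. By Facts~\ref{facts}(\ref{h90}) we can multiply $w$ by a constant of absolute value $1$ so that
\begin{equation}\label{inv}
|\gamma w-w|<1\quad\text{on }D_\rho\text{ for all }\gamma\in\Gamma''.
\end{equation}

\smallskip
\emph{Step 4. We spread out.} By Facts~\ref{facts}(\ref{germ}) there is an \'etale germ $(S_0,s_0)\to(S,s)$ with $\HH(s_0)=E_0$. It has Galois covers $S'$, $S_1$, $S''$ corresponding to $E'$, $E_1$, $E''$. Let $Z\subset X_s$ be the image of $D_\rho$. The same fact lifts $X\to S$ to $X\to S_0$ near $Z$, and gives an equivariant map $X'\to S'$ there. Near $Z$, the space $X''=X'\times_{S'}S''$ is a $\Gamma''$-torsor over $X$, and $X'\times_{S_0}S_1$ is a disjoint union of its translates. Let $Z''\subset X''$ be the preimage of $Z$.

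By \eqref{weier} for $D_{\rho'}$, we can approximate $w$ by a function defined on a neighborhood of $Z''$ in $X''$. We replace $w$ by this function. Then $X''\to S''\times\A^1$ is \'etale along $Z''$ and identifies $Z''$ with $\{s''\}\times\{|w|\le1\}$. So it is an open immersion near $Z''$. By \eqref{weier}, $Z$ has a basis of neighborhoods that are rational in $W$. Choose one, $W_1$, over which all of the above holds and which maps into an affinoid neighborhood of $s_0$.

Let $W_0$ be a small rational neighborhood of $s_0$ in that affinoid, with preimage $W_0''\subset S''$. Then $B=W_0''\times\{|w|\le1\}$ is contained in the preimage of $W_1$. Let $c_j\in\OO(W''_0)^\times$ be the restriction of $f_j$ to $w=0$. On the disc $Z''$ we have $|f_j/c_j-1|<1$, because $f_j$ is a unit. For small $W_0$, these inequalities and \eqref{inv} hold on all of $B$. In particular $B$ is $\Gamma''$-stable. The norms $h_j=\prod_{\gamma\in\Gamma''}\gamma c_j\in\OO(W_0)^\times$ satisfy $|h_j/f_j^{|\Gamma''|}-1|<1$ on $B$. Hence $W_0\{h\}$ is a basic neighborhood of $(s_0,V\cap E_0)$.

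Apply the theorem to $S''\to S_0$ and $W_0\{h\}$, and get an $H_0$-torsor $P_0\to U_0$. Let $U\subset W\{f\}$ be the quotient by $\Gamma''$ of the part of $B$ over $U_0$. It is rational in $W_1$: it is cut out of the preimage of $U_0$ by bounding the coefficients of the characteristic polynomial of $w$. It contains $(x,V)$, because $|w|<1$ over $x$. Put $H=H_1\times H_0$, and let $P\to U$ be the pullback of $S_1\times_{S_0}P_0$. Then $X'\times_XP$ is a disjoint union of translates of $(S''\times_{S_0}P_0)\times\{|w|\le1\}$, so it is good.
\end{proof}

\section{Uniformization at Abhyankar Points}\label{sec-abh}

\begin{prop}\label{abh} Theorem~\ref{local} holds at points with $\delta(x)=d$, provided that it holds in case (II) in dimensions less than $d$.
\end{prop}
\begin{proof}
\emph{Step 1. Algebraization.} As in Step 1 above, choose \'etale coordinates $u$ realizing $\delta(x)$. Then $\HH(x')$ is finite separable over the completion of $C(\pi,u)$. By Krasner's lemma it has a dense $\Gamma$-stable subfield $F'$, finite and separable over $C(\pi,u)$. Put $F=F'^{\,\Gamma}$. By Facts~\ref{facts}(\ref{germ}) we may assume that $X'\to X$ is the analytification of a torsor $\Spec\mathcal A'\to\Spec\mathcal A$ with function fields $F'$ and $F$. In case (II), $\mathcal A$ is a smooth $k[\pi^{\pm1}]$-algebra. After approximating and shrinking $W$, we may assume $f_j\in F$.

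Let $\kappa'$ be the residue field of $F'^\circ=F'\cap\HH(x')^\circ$. It is finitely generated over $k$, of transcendence degree $e\le d$. Choose $t_1,\dots,t_m\in F'$ whose values form a basis of $|F'^\times|/|C^\times|$. By Facts~\ref{facts}(\ref{h90}) we can arrange that $|\gamma t_j/t_j-1|<1$ for all $\gamma\in\Gamma$. Let $\Theta$ be the $\oo$-span of the monomials $ct^\nu$, $c\in C^\times$, of absolute value $\le1$. Let $\p$ be the ideal spanned by those of absolute value $<1$, so that $\Theta/\p=k$.

Let $y_1,\dots,y_e$ lift a separating transcendence basis of $\kappa'$. The localization of $\Theta[y]$ at $\p\Theta[y]$ is the valuation ring of $C(t,y)$. By \cite[Theorem 3.4]{KK1}, $F'$ lies in the inertia field of $C(t,y)$. Hence $F'^\circ=A_{\p A}$ for a smooth $\Theta$-subalgebra $A\subset F'^\circ$ such that $\ov A=A/\p A$ is a domain.

The translates of $A$ generate a finitely generated $A$-algebra, which lies in some $A[1/g]$ with $g\notin\p A$. Inverting the norm of $g$, we make $A$ stable under $\Gamma$. Put $A_0=A^\Gamma$. By inverting further invariant elements outside $\p A$, we arrange the following.
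\begin{itemize}
\item Each of $\pi$ and the $f_j$ is a monomial times a unit of $A$. In particular $\p A=\sqrt{\pi A}$.
\item $A[1/\pi]=\mathcal A'[1/h]$ for some $h\in\mathcal A$.
\item The image of $\Gamma$ in $\operatorname{Aut}(\kappa')$ acts freely on $\Spec\ov A$.
\item The compact set $Z=\{|A_0|\le1\}\subset X$ lies in the interior of $W$. This is possible because these sets shrink to $\{x\}$.
\end{itemize}
These properties survive further such localizations. Since $A_0\subset\mathcal A[1/h]$, the set $Z$ has a basis of neighborhoods that are rational in $W$.

\smallskip
\emph{Step 2. The residual valuation.} Assume first that $e\ge1$. Taking norms shows that the $|\Gamma|$-th power of any element of $\ov A^\Gamma$ lifts to $A_0$. So $\Spec\ov A^\Gamma\to\Spec A_0/\pi$ is a universal homeomorphism. Likewise, $V$ induces a unique valuation ring $\ov V$ of $\kappa'^{\,\Gamma}$.

Apply Proposition~\ref{alg} to $\ov A^\Gamma\subset\ov A$, to $\ov V$, and to the non-zero residues of the $f_j$. After localizing $A$, we get an elementary abelian group $H$, an $H$-torsor over $\ov A^\Gamma$, and rings $\ov R\subset\ov B=\ov R[1/\bar z_1\cdots\bar z_r]$. The torsor comes from $A_0/\pi$, and it lifts to the henselization of $A_0$ along $\pi$. So it lifts to an $H$-torsor $P^\sharp$ over an \'etale $A_0$-algebra $A_0^\sharp$ with $A_0^\sharp/\pi=A_0/\pi$.

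Put $B=A\otimes_{A_0}P^\sharp$ and $G=\Gamma\times H$. Then $B$ is smooth over $\Theta$, $B/\p B=\ov B$, and $B[1/\pi]$ is a $G$-torsor over $A_0^\sharp[1/\pi]$. Lift the $\bar z_i$ to $z_i\in B$ and put $\varphi=z_1\cdots z_r$. We may invert any element of $B$ that is a unit modulo $\p$, by inverting its norm in $A_0^\sharp$. So we may assume that $B$ is \'etale over $\Theta[z_1,\dots,z_e][1/\varphi]$.

\smallskip
\emph{Step 3. Gluing.} Let $R\subset B$ be the preimage of $\ov R$. It is $G$-stable and contains the $f_j$. For $\gamma\in G$, the elements $\gamma t_j/t_j$ and $\gamma z_i/z_i$ with $i\le r$ are units of $R$.

Order the monomials $M=C^\times t^{\Z^m}\varphi^{\Z}$ lexicographically, with $\varphi$ infinitesimally positive. The preimage of $k[z]$ in $\Theta[z][1/\varphi]$ is
\[
\Sigma=\oo[M^+][z_1,\dots,z_e]/(z_1\cdots z_r-\varphi).
\]
We have $R=B\times_{\ov B}\ov R$ and $\Sigma=\Theta[z][1/\varphi]\times_{k[z][1/\varphi]}k[z]$. \'Etale algebras glue along fiber products of rings in which one map is surjective \cite[Tag 08KQ]{St}. So $R$ is \'etale over $\Sigma$.

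Apply Lemma~\ref{toric} to $M$. One of the $\tau_j$ can be taken to be $\varphi$. Therefore $\Sigma$ is a filtered union of rings $\Sigma_\alpha$ of the form
\[
\oo[\tau_0,\dots,\tau_m,z]/(\tau_0\cdots\tau_mz_1\cdots z_r-a)\qquad\text{or}\qquad k[\tau_1,\dots,\tau_m,z],
\]
in cases (I) and (II) respectively. Descend $R$ to an \'etale algebra $R_{\alpha_0}$ over some $\Sigma_{\alpha_0}$, and put $R_\alpha=R_{\alpha_0}\otimes_{\Sigma_{\alpha_0}}\Sigma_\alpha\subset R$.

For large $\alpha$, the ring $R_\alpha$ contains $\pi$, the $f_j$, the translates of generators of $R_{\alpha_0}$, and the units listed above together with their inverses. Then $R_\alpha$ is $G$-stable, as are the ideals $\tau_jR_\alpha$ and $z_iR_\alpha$ for $i\le r$. For large $\alpha$ we also have $R_\alpha[1/\pi]=B[1/\pi]$, and $\pi$ has the same zero set as $\varphi\prod\tau_j$. So the affinoid
\[
Y_\alpha=\{|R_\alpha|\le1\}\subset(\Spec B[1/\pi])^{\an},
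\]
whose ring of power-bounded functions is the completion of $R_\alpha$, is good for $G$.

If $e=0$, we reach the same conclusion with $H=1$, $A_0^\sharp=A_0$ and $R=B=A$, omitting $z$ and $\varphi$.

\smallskip
\emph{Step 4. The quotient is a subdomain of $X$.} Put $U_\alpha=Y_\alpha/G\subset X^\sharp=(\Spec A_0^\sharp[1/\pi])^{\an}$. The rings $A_0$ and $A_0^\sharp$ have the same completion. By Facts~\ref{facts}(\ref{germ}), the map $X^\sharp\to X$ identifies a neighborhood of $Z^\sharp=\{|A_0^\sharp|\le1\}$ with a rational neighborhood $W_1\subset W$ of $Z$.

Since $\pi B\subset R$, a real seminorm that is bounded by $1$ on $R$ is bounded by $1$ on $B$. Thus $\bigcap U_\alpha\subset Z^\sharp$. By compactness, $U_\alpha$ is a Weierstrass domain in $W_1$ for large $\alpha$. It lies in $W\{f\}$. It contains $(x,V)$ because $\ov R$ is integral over a subring of $\ov V$. Take $U=U_\alpha$, and let $P$ be the restriction of $P^\sharp$.
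\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Use Propositions~\ref{terminal} and~\ref{abh} and induction on $d$, first in case (II) and then in case (I). For $d=0$ only Proposition~\ref{abh} is needed, and its hypothesis is empty.
\end{proof}

\section{Projections of Bounded Order}\label{sec-proj}

From now on we are in case (I), and $p=0$ is allowed. Put
\[
b_n=(n+2)!-n!=(n+1)!+n\,(n+1)!+n\cdot n!.
\]

Let $\W$ be a finite-dimensional $C$-vector space. A \emph{form} is a non-zero homogeneous polynomial function $\Phi$ on some power $\W^m$. Given a basis of $\W$ and integers $w_i\ge0$, give weight $w_i$ to the $i$-th coordinate on each factor. Let $\wt(\Phi)$ be the least weight of a monomial of $\Phi$. The sum of the terms of this weight is an \emph{initial form} of $\Phi$.

\begin{defn} A form $\Phi$ has \emph{slope $\le A$} if $\wt(\Phi)\le A\sum w_i$ for all bases and all weights.
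\end{defn}

Bounds on slopes add under products.

\begin{lemma}\label{slope}\leavevmode
\begin{enumerate}
\item Let $\Phi_\tau$, $\tau\in C$, be a polynomial family of fixed degree, with $\Phi_0$ of slope $\le A$. Then all but countably many $\Phi_\tau$ have slope $\le A$. In particular, $\Phi$ has slope $\le A$ if one of its initial forms does.
\item Let $(\lambda_u)$ be a basis of $\W^*$. For a set $\sigma$ of $m$ indices, let $[\sigma]=\det(\lambda_u(s_j))_{u\in\sigma,\,j\le m}$. A product of such brackets in which each index occurs at most $A$ times has slope $\le A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix the weights. For a fixed basis, the polynomials violating the inequality form a linear subspace that is stable under a parabolic subgroup of $\GL(\W)$. The union of its translates is therefore closed. It misses $\Phi_0$, so it contains $\Phi_\tau$ for only finitely many $\tau$. There are countably many choices of weights. An initial form is a limit of multiples of translates of $\Phi$.

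(2) The weight of $\mu_1\wedge\dots\wedge\mu_m$ is the sum over $j$ of the largest weight in the coset $\mu_j+\langle\mu_1,\dots,\mu_{j-1}\rangle$. Order the indices, and let $w'(u)$ be the largest weight in $\lambda_u+\langle\lambda_{u'}:u'<u\rangle$. Then $\sum_u w'(u)=\sum w_i$ and $\wt[\sigma]\le\sum_{u\in\sigma}w'(u)$.
\end{proof}

For a lattice $\Lambda\subset\W$, scale $\Phi$ to have Gauss norm $1$ on $\Lambda^m$. Let $\ov\Phi$ be its reduction, a form on $\ov\Lambda=\Lambda\otimes k$.

\begin{prop}\label{lattice} Let $\Phi$ have slope $\le A$, with $A$ an integer. Then there is a lattice $\Lambda$ such that, for every hyperplane $h\subset\ov\Lambda$, the form $\ov\Phi$ vanishes to order at most $A$ along $h^m$.
\end{prop}
\begin{proof}
Identify $\W$ with $C^r$. Let $I$ be the ideal generated by the coefficients of $\Phi\circ\gamma$ in the ring of polynomials in a matrix $\gamma$. Consider an arc $\gamma(\tau)=u\operatorname{diag}(\tau^{w_i})u'$, with $u,u'\in\GL_r(C[[\tau]])$. Along it,
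\[
\operatorname{ord}I\le\wt(\Phi\circ u(0))\le A\operatorname{ord}\det\gamma .
\]
By the valuative criterion, $\det^A$ is integral over $I$. An equation of integral dependence gives a constant $c$ with $|\det\gamma|^A\le c\,\|\Phi\circ\gamma\|$ for all matrices $\gamma$ over $\oo$.

On such matrices with $\det\gamma\neq0$, consider
\[
\psi(\gamma)=|\det\gamma|^{A+1/2}/\|\Phi\circ\gamma\|\le c\,|\det\gamma|^{1/2}.
\]
Its supremum is the supremum over an affinoid $\{|\det\gamma|\ge\eps\}$. Cover this affinoid by the rational domains on which a given coefficient of $\Phi\circ\gamma$ is the largest. On each of them $\psi^2$ is the absolute value of an analytic function. By the maximum principle, $\psi$ attains its supremum at some $\gamma$. Put $\Lambda=\gamma\oo^r$.

Let $e_1,\dots,e_r$ be a basis of $\Lambda$ with $h=\langle\bar e_2,\dots,\bar e_r\rangle$, and let $\mu$ be the order of $\ov\Phi$ along $h^m$. Replace $e_1$ by $\lambda e_1$, with $|\lambda|<1$ close to $1$. This multiplies $\psi$ by $|\lambda|^{A+1/2-\mu}$. Hence $\mu\le A$.
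\end{proof}

Now let $\W$ be the space of polynomials of degree $\le N$ in each of $x_1,\dots,x_n$, with $N\geq 1$. These are the sections of an ample line bundle on $(\PP^1)^n$. We use the resultant $\Res(s_0,\dots,s_n)$ of $n+1$ sections of ample line bundles, see \cite{GKZ,Rem}. It vanishes exactly when the sections have a common zero. Up to non-zero constants it is symmetric and multiplicative. If $s_1,\dots,s_n$ have a finite zero cycle, it is proportional, as a function of $s_0$, to the product of the values of $s_0$ on this cycle.

For $s_i\in\W$ put $J=\det(s_i,\,x_1\partial_1s_i,\dots,x_n\partial_ns_i)_{0\le i\le n}$. This is a section of the $(n+1)$-st power of the line bundle. It vanishes on the toric boundary, and it equals $s_0^{n+1}\det(x_j\partial_j(s_i/s_0))$ where $s_0\neq0$. Choose distinct $a_0,\dots,a_N\in\oo$, and put
\[
g=\prod_{i=1}^n\prod_{j=1}^N(x_i-a_j)\in\W.
\]

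\begin{lemma}\label{res}\leavevmode
\begin{enumerate}
\item The form $\Res$ on $\W^{n+1}$ is irreducible and has slope $\le(n+1)!$.
\item We have $\Res(J,s_1,\dots,s_n)=\Res(s_0,\dots,s_n)\,D(s_1,\dots,s_n)$ for a form $D$ of slope $\le n\,(n+1)!$.
\item Let $f\in\W$. For all but countably many $c\in C$, the form $\Res(f+cg,\,\cdot\,)$ on $\W^n$ has slope $\le n\cdot n!$.
\end{enumerate}
\end{lemma}
\begin{proof}
The hyperplanes $u_i\in\Z$ and $u_i-u_j\in\Z$ cut $[0,N]^n$ into $n!N^n$ unimodular simplices $\sigma$. Each lattice point lies in at most $(n+1)!$ of them. They are the domains of linearity of the convex piecewise linear function with values $\theta(u)=\sum u_i^2+\sum_{i<j}(u_i-u_j)^2$ at lattice points. We compute the initial forms for the weights $\theta$ by putting $s_i=\sum_ua_{iu}\tau^{\theta(u)}x^u$, with indeterminates $a_{iu}$.

Fix $\sigma$. Rescale the $x_j$ by powers of $\tau$, and all the $s_i$ by a common power, so that $s_i\equiv\sum_{u\in\sigma}a_{iu}x^u$ modulo $\tau$. By unimodularity, the reductions of $s_1,\dots,s_n$ have one simple common zero in the torus. It lifts to a zero $P_\sigma$. Different $\sigma$ give zeros with different valuations. The intersection number is $n!N^n$, so these are all the zeros.

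Modulo $\tau$, the vector $(x^u)_{u\in\sigma}$ at $P_\sigma$ is $\lambda\cdot(\pm[\sigma\setminus u])_{u\in\sigma}$ for a scalar $\lambda$, the brackets being taken in $s_1,\dots,s_n$. Therefore
\[
s_0(P_\sigma)\equiv\pm\lambda[\sigma],\qquad (J/s_0^{n+1})(P_\sigma)\equiv\pm[\sigma]^{-n}\prod_{u\in\sigma}[\sigma\setminus u].
\]
By the first formula, the initial form of $\Res$ divided by $\prod_\sigma[\sigma]$ does not depend on $s_0$. By symmetry it is constant. Lemma~\ref{slope} now bounds the slope. The zero set of $\Res$ is irreducible and the initial form is squarefree, so $\Res$ is irreducible. This proves (1).

A common zero of $s_0,\dots,s_n$ is a zero of $J$. So $\Res(s_0,\dots,s_n)$ divides $\Res(J,s_1,\dots,s_n)$, and the quotient $D$ has degree $0$ in $s_0$. Up to a constant,
\[
\Res(J,s_1,\dots,s_n)=\Res(s_0,\dots,s_n)^{n+1}\prod_\sigma(J/s_0^{n+1})(P_\sigma).
\]
Hence $D$ has initial form $\prod_\sigma\prod_{u\in\sigma}[\sigma\setminus u]$, up to a constant. This proves (2).

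The form $\Res(g,\cdot)$ is the product of the resultants of the walls $\{x_i=a_j\}\cong(\PP^1)^{n-1}$. Fix $i$. Use the basis of $\W$ formed by Lagrange polynomials in $x_i$ times monomials in the other variables. The walls with this $i$ involve disjoint sets of coordinates. By the computation above in dimension $n-1$, their product has slope $\le n!$. So $\Res(g,\cdot)$ has slope $\le n\cdot n!$. Apply Lemma~\ref{slope}(1) to $\Res(\tau f+g,\cdot)$ to get (3).
\end{proof}

From now on $(\Omega,v)$ denotes an algebraically closed valued extension of $C$, of any rank, with valuation ring $V$ and maximal ideal $\m$. We assume $V/\m=k$ and $V[1/\pi]=\Omega$. The \emph{order} of a polynomial over $\oo$ is the order of vanishing of its reduction at the origin.

\begin{cor}\label{proj} Let $f_c=f+cg$ be as in Lemma~\ref{res}(3), and let $x\in\Omega^n$.
\begin{enumerate}
\item Suppose that $f_c(x)=0$ and that $C(x)$ has transcendence degree $n-1$. Then $C(x)$ has generators $y_1,\dots,y_n\in\m$ that satisfy a polynomial relation over $\oo$ of order $\le n\cdot n!$.
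\item Suppose that the $x_i$ are algebraically independent. Then there are generators $y_0,\dots,y_n\in\m$ of $C(x)$, and polynomials $Q(Y_0,\dots,Y_n)$ and $\Delta(Y_1,\dots,Y_n)$ over $\oo$, such that:
\begin{itemize}
\item $Q(y)=0$, and both $Q(Y_0,0,\dots,0)$ and $\Delta$ have order $\le b_n$;
\item the normalization $A'$ of $C[y_1,\dots,y_n,1/\Delta]$ in $C(x)$ is finite \'etale over it, and $\Spec A'$ is open in $\Spec C[x^{\pm1},1/f_c]$.
\end{itemize}
\end{enumerate}
\end{cor}
\begin{proof}
Apply Proposition~\ref{lattice}. In (1) use $\Res(f_c,\cdot)$. In (2) use the product of $\Res$, $D$ and $\Res(f_c,\cdot)$, in separate variables. Scale each form to have norm $1$ on the resulting $\Lambda$. Choose $e\in\Lambda$ with $v(e(x))$ minimal. Let $h\subset\ov\Lambda$ be the kernel of $s\mapsto s(x)/e(x)\bmod\m$.

Take $s_i\in\Lambda$ whose reductions are general elements of $h$, and put $y_i=s_i(x)/e(x)\in\m$. For each of our forms $\Phi$, the order of the polynomial $\Phi((s_i-Y_ie)_i)$ is the order of $\ov\Phi$ along $h^m$. The lifts of the given reductions are Zariski dense in $\W$. A general linear projection to a hypersurface is birational, so we may assume that the $y_i$ generate $C(x)$. In (1), the relation is $\Res(f_c,(s_i-Y_ie)_i)$.

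In (2) we may also assume that $e,s_1,\dots,s_n$ have no common zero. They then define a finite map $\phi\colon(\PP^1)^n\to\PP^n$. Put
\[
Q=\Res((s_i-Y_ie)_{i\ge0}),\qquad\Delta=D((s_i-Y_ie)_{i\ge1})\cdot\Res(f_c,(s_i-Y_ie)_{i\ge1}).
\]
A linear change of its arguments multiplies $\Res$ by a constant. So, by generality, $Q(Y_0,0,\dots,0)$ has the same order as $Q$. Let $J$ be formed from $e,s_1,\dots,s_n$. By Lemma~\ref{res}(2), neither $J$ nor $f_c$ vanishes over $\{\Delta\ne0\}\subset\A^n$. Thus the preimage of this set lies in the torus and avoids $\{f_c=0\}$, and $\phi$ is \'etale on it.
\end{proof}

\section{Schematic Uniformization in Large Residue Characteristic}\label{sec-large}

Call an integer $b$ \emph{small} if $b!$ is invertible in $k$. For algebraically independent $t=(t_1,\dots,t_n)$ in $\Omega$, let $M(t)=C^\times t^{\Z^n}$. Let $T(t)$ be the henselization of $\oo[M(t)^+]$ at the center of $V$. By normality it is a subring of $V$. Put
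\[
\cT(t)=\bigcup_NT(t^{1/N}),\qquad\cS(t)=\cT(t)[1/\pi],
\]
where $N$ runs over the integers invertible in $k$. The normal domain $\cS(t)$ is ind-\'etale over $C[t^{\pm1}]$. It is generated over $T(t)[1/\pi]$ by the $t_i^{1/N}$.

\begin{defn} We say that $t$ \emph{uniformizes} a smooth $C$-subalgebra $A\subset\Omega$ if $A\subset\cS(t)$ and $\Omega^1_{A/C}\otimes_A\cS(t)\to\Omega^1_{\cS(t)/C}$ is an isomorphism.
\end{defn}

\begin{lemma}\label{abhyankar}\leavevmode
\begin{enumerate}
\item Every unit of $\cS(t)$ is an element of some $M(t^{1/N})$ times a unit of $\cT(t)$. In particular $\cS(t)^\times\cap V\subset\cT(t)$.
\item Every finite \'etale $\cS(t)$-algebra of small degree is split.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{toric}, $\cT(t)$ is a filtered colimit of strict henselizations of semistable rings with equation $\tau_0\cdots\tau_m=a$. By \cite[Lemma A.2]{Z}, $\oo$ is a filtered union of regular noetherian rings $\oo_i$ on which $\{a=0\}$ has strict normal crossings. The corresponding semistable rings over $\oo_i$ are log regular, with locus of triviality $\{a\ne0\}$. Their log structure is generated by the $\tau_j$ and by elements of $C$.

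Consider the locus of triviality of a strictly local log regular scheme. Every unit on it is a monomial times a unit of the local ring \cite[Theorem 11.6]{Kato}. Every Galois cover of it of invertible degree is split by extracting roots of monomials, of invertible order \cite[Theorem 7.6]{Ill}. A cover of small degree has a Galois closure of invertible degree. Now pass to the limit.
\end{proof}

\begin{lemma}\label{change} Let $t'_i=u_it_i$ with $u_i\in T(t)^\times$. Suppose that $\m\cap\oo[M(t')^+]$ generates the maximal ideal of $T(t)$. Then $t'$ is algebraically independent, $T(t')=T(t)$ and $\cS(t')=\cS(t)$.
\end{lemma}
\begin{proof}
Choose an \'etale $\oo[M(t)^+]$-algebra $E\subset T(t)$ containing the $u_i^{\pm1}$. It is of finite type over its subring $\oo[M(t')^+]$, and unramified at the center of $V$. So $t'$ is a transcendence basis of $\Frac E$, and $\oo[M(t')^+]$ is normal. An injective unramified map from a normal domain to a domain is \'etale \cite[18.10.1]{EGA}. Hence the henselizations agree. Finally, the $u_i$ have $N$-th roots in $T(t)$.
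\end{proof}

\begin{lemma}\label{ascent} Let $y_0,\dots,y_n\in\m$ satisfy $Q(y)=0$, where $Q$ has coefficients in $\oo$ and $Q(Y_0,0,\dots,0)$ has small order. Suppose that $y_1,\dots,y_n\in\cT(t)$, and that $t$ uniformizes a localization $A$ of $C[y_1,\dots,y_n]$. Then $t$ uniformizes every finite \'etale $A$-algebra $A'\subset C(y_0,\dots,y_n)$.
\end{lemma}
\begin{proof}
By Hensel's lemma, $y_0$ is a root of a monic polynomial of small degree over $\cT(t)$. The image of $A'\otimes_A\cS(t)$ in $\Omega$ is a direct factor, since $\cS(t)$ is normal. It is thus a connected finite \'etale algebra of small degree. It equals $\cS(t)$ by Lemma~\ref{abhyankar}.
\end{proof}

\begin{prop}\label{rational} Suppose that $b_n$ is small. Let $x_1,\dots,x_n\in\m$ be algebraically independent, and let $0\ne f\in C[x]$. Then some transcendence basis of $C(x)$ uniformizes $C[x,1/f]$.
\end{prop}
\begin{proof}
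We use induction on $n$. The case $n=0$ is trivial.

\smallskip
\emph{Step 1. Reduction to a polynomial of small order.} Apply Corollary~\ref{proj}(2), with $v(c)>v(f(x))$. It suffices to find $t$ in $C(y_1,\dots,y_n)$ that uniformizes $C[y_1,\dots,y_n,1/\Delta]$ and has $y_1,\dots,y_n\in\cT(t)$. Indeed, $t$ then uniformizes $C[x^{\pm1},1/f_c]$ by Lemma~\ref{ascent}. By Lemma~\ref{abhyankar}, the $x_i$ and $c/f_c$ lie in the maximal ideal of $\cT(t)$. So $f/f_c=1-cg/f_c$ is a unit.

After a linear change over $\oo$, the polynomial $\Delta(0,\dots,0,Y)$ has small order $b$. We may assume $b\ge1$, multiplying $\Delta$ by $Y$ if necessary. Write $y'=(y_1,\dots,y_{n-1})$ and $y=y_n$.

\smallskip
\emph{Step 2. We uniformize the base.} Let $\Delta^{(j)}$ be the $j$-th derivative of $\Delta(y',Y)$, for $0\le j<b$. Over the henselization of $\oo[y']$ at the origin, factor $\Delta^{(j)}=W_jU_j$. Here $W_j$ is monic with reduction $Y^{b-j}$, and $U_j(0)$ is a unit. Let $\mathcal R\subset\m$ be the set of roots of all the $W_j$. They are separable over $C(y')$, because $b$ is small. Let $\Pi$ be the product of their distinct minimal polynomials.

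By induction, some $t'$ in $C(y')$ uniformizes a localization of $C[y']$ that contains the coefficients of $\Pi$ and inverts its discriminant and $y_1,\dots,y_{n-1}$. Then the $W_j$ and $U_j$ have coefficients in $\cT(t')$. For $\alpha\in\mathcal R$, the algebra $\cS(t')[\alpha]$ is finite \'etale of small degree. Hence $\alpha\in\cS(t')$, and $\alpha\in\cT(t')$ by normality. The non-zero differences of elements of $\mathcal R$ are units of $\cS(t')$.

\smallskip
\emph{Step 3. The last coordinate.} Let $\gamma=\max_{\beta\in\mathcal R}v(y-\beta)$, and consider the ball $\{v(Y-y)\ge\gamma\}$. If a polynomial has a small number $e\ge1$ of roots in this ball, its derivative has $e-1$. To see this, rescale the ball and reduce. So some $\Delta^{(j)}$ has exactly one root $\alpha$ in the ball, counted with multiplicity, and $v(y-\alpha)=\gamma$.

Take $N$ sufficiently divisible, and put $s=(t'^{1/N},y-\alpha)$. For $\beta\in\mathcal R\setminus\{\alpha\}$ we have
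\[
y-\beta=(y-\alpha)+(\alpha-\beta),\qquad v(y-\beta)=\min\{v(y-\alpha),v(\alpha-\beta)\},
\]
by the maximality of $\gamma$. Both summands are monomials times units of $T(s)$. Dividing by one of least value shows that the same is true of $y-\beta$. Also $y\in T(s)$. Thus $\Delta$ is a unit of $\cS(s)$. Since $d\alpha$ is a combination of $dy_1,\dots,dy_{n-1}$, the tuple $s$ uniformizes $C[y',y,1/\Delta]$.

\smallskip
\emph{Step 4. We make the coordinate rational.} Put $z=\Delta^{(j)}(y)\in C(y',y)$. Let $\mathfrak q\subset T(s)$ be the ideal generated by the monomials of positive value. Every other root $\beta$ of $W_j$ has $v(\alpha-\beta)<\gamma$, so $(y-\beta)/(\alpha-\beta)\in1+\mathfrak q$. Also $U_j(y)\equiv U_j(\alpha)$ modulo $\mathfrak q$. Hence $z=\mu u\,(y-\alpha)$, where $\mu\in M(t'^{1/N})$ and $u$ is congruent modulo $\mathfrak q$ to a unit of $T(t'^{1/N})$. We may assume that this unit has residue $1$.

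Put $s'=(t'^{1/N},z/\mu)$, and let $I\subset T(s)$ be generated by $\m\cap\oo[M(s')^+]$. It contains $\mathfrak q$ and the maximal ideal of $T(t'^{1/N})$. So $u\equiv1$ modulo $I$. Each monomial in $s$ of value $0$ is then congruent to the corresponding monomial in $s'$, and hence to a constant. Thus $I$ is maximal. By Lemma~\ref{change}, $T(s)=T(s')=T(t'^{1/N},z)$. So $t=(t',z)$ has the properties required in Step 1.
\end{proof}

\begin{thm}\label{schematic} Suppose that $b_n$ is small. Let $F\subset\Omega$ have transcendence degree $n$ over $C$, with $n+1$ generators in $\m$ that satisfy a relation of small order. Let $A$ be a smooth affine model of $F$, and let $f_1,\dots,f_s\in A^\times\cap V$. Then there is a subring $E\subset F\cap V$ containing the $f_j$, such that $E$ is \'etale over a semistable ring as in Lemma~\ref{toric} and $\Spec E[1/\pi]$ is open in $\Spec A$.
\end{thm}
\begin{proof}
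After a linear change, the generators $y_0,\dots,y_n$ satisfy a relation as in Lemma~\ref{ascent}. By Hensel's lemma $y_0$ has small degree over the henselization of $C(y_1,\dots,y_n)$, so $F$ is separable over this rational field. Choose $\Delta$ divisible by $y_1\cdots y_n$, such that the normalization of $C[y_1,\dots,y_n,1/\Delta]$ in $F$ is \'etale over it and defines an open of $\Spec A$. By Proposition~\ref{rational} and Lemma~\ref{ascent}, some $t\in F^n$ uniformizes $A$.

We now remove the roots of $t$. After a monomial change, $t_1,\dots,t_r$ have value $0$, and the other values are independent modulo $v(C^\times)$. Put $L=\Frac T(t)$; it contains the $N$-th roots of $t_1,\dots,t_r$. By Kummer theory $FL=L(\tau)$, with $\tau=(t_1,\dots,t_r,\tau_{r+1},\dots,\tau_n)$. Here the $\tau_j\in\m$ form a basis of the lattice of those fractional monomials in $t_{r+1},\dots,t_n$ that lie in $FL$.

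Let $R$ be the local ring, at the center of $V$, of the normalization of $\oo[M(t)^+]$ in $F$. Then $R^h=T(\tau)$, as both are the normalization of $T(t)$ in $FL$. Since $\tau_j^N\in R$, the elements $\tau_j\otimes1$ and $1\otimes\tau_j$ generate the same ideal of the normal ring $R^h\otimes_RR^h$. By faithfully flat descent, $\tau_jR^h=t'_jR^h$ for some $t'_j\in R$. Put $t'_i=t_i$ for $i\le r$. The monomials of value $0$ are unchanged, so Lemma~\ref{change} applies and gives $R^h=T(t')$.

Now $t'\in F^n$ and $F\subset\Frac T(t')$. Hence $R=F\cap T(t')$ is a local ring of an \'etale $\oo[M(t')^+]$-algebra \cite[Ch.~X]{Ray}. By normality and faithful flatness, $F\cap\cT(t')=R$ and $F\cap\cS(t')=R[1/\pi]$. As $\cS(t')=\cS(t)$, we get $f_j\in R$ and $A\subset R[1/\pi]$, and this inclusion induces an isomorphism on differentials.

By Lemma~\ref{toric} the same holds for a subring $E\subset R$ that is \'etale over a semistable ring. The map $\Spec E[1/\pi]\to\Spec A$ is \'etale and birational, so it is an open immersion.
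\end{proof}

\section{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}

\begin{proof}
We may assume that $\X$ is affine. By Elkik's algebraization \cite[Theorem 3.1.3]{T3}, $X$ is an affinoid domain in the analytification of a smooth affine variety. Let $C$ be the completed algebraic closure of $K$.

Every adic point of $X_C$ specializes to a valued point, and $X_C$ is quasi-compact. Over $C$ it is therefore enough to find, for each valued point $(x,V)$, a good torsor $Y\to U$ under a group of the required kind, with $(x,V)\in U\subset X_C$. For Theorem~\ref{thmA} this is Theorem~\ref{local} with $\Gamma=1$.

\smallskip
\emph{Step 1. Theorem~\ref{thmB} over $C$.} Let $n\le d$ be the dimension of the Zariski closure of $x$ in the variety. Choose \'etale coordinates $t_1,\dots,t_d$ at the generic point of this closure, such that the closure is given by $t_{n+1}=\dots=t_d=0$. Then $\HH(x)$ is generated over the completion of $C(t_1,\dots,t_n)$ by a simple root $z$ of some polynomial $f(t_1,\dots,t_n,Z)$ over $C$.

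Apply Lemma~\ref{res}(3) in $n+1$ variables, with $|c|$ very small. By the lemmas of Hensel and Krasner, $f_c$ has a simple root $z_c\in\HH(x)$ that is again a generator. Put $F=C(t_1,\dots,t_n,z_c)$. By Corollary~\ref{proj}(1), it has generators satisfying a relation of order at most $(n+1)(n+1)!$. For $n\ge1$ this is at most $b_n\le b_d$, so Theorem~\ref{schematic} applies to $F$. For $n=0$ we have $F=C$, and its conclusion is trivial.

Let $A$ be a smooth affine model of $F$. By Facts~\ref{facts}(\ref{germ}), the germ at $x$ is isomorphic to the germ of $(\Spec A)^{\an}\times\A^{d-n}$ at $(x,0)$. The field $F$ is dense in $\HH(x)$. So, after localizing $A$, any given neighborhood of $(x,V)$ contains the product of a small polydisc and a set $\{|f_j|\le1\}$ with $f_j\in A^\times\cap V$. Take $E$ from Theorem~\ref{schematic}. The product of $\{|E|\le1\}$ with the polydisc is a good affinoid open containing $(x,V)$.

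\smallskip
\emph{Step 2. Descent.} The field $K^{\mathrm{sep}}$ is dense in $C$. So our finitely many affinoid opens $U$ and $G$-torsors $Y\to U$ are defined over a finite Galois extension $K'$. Enlarge $K'$ and perturb slightly, so that $a$, the coordinates $T_1,\dots,T_n$, and a $G$-stable finite set of topological generators of $\OO(Y_C)^\circ$ are all defined over $K'$. Put $T_0=a/(T_1\cdots T_m)$.

These functions topologically generate a $G$-stable admissible $\OO_{K'}$-algebra $B$ with $B\widehat\otimes\oo=\OO(Y_C)^\circ$. By faithful flatness, $\Spf B$ is \'etale over the standard semistable model. Its special fiber is reduced, so $B=\OO(Y)^\circ$. Hence $Y\to X_{K'}$ extends to a $G$-invariant morphism $\Spf B\to\X_{\OO_{K'}}$.

\smallskip
\emph{Step 3. The discretely valued case.} We may assume that $a=\varpi^e$ for a uniformizer $\varpi$. The valuations of $T_0,\dots,T_m$ map $Y$ to the simplex $\{u_j\ge0,\ \sum u_j=e\}$. This map is $G$-invariant, because the ideals $T_jB$ are stable. Cut the simplex into unimodular simplices by the hyperplanes $u_i+\dots+u_j\in\Z$. The barycentric coordinates of each piece correspond to monomials $T'_0,\dots,T'_m$ in $\varpi$ and the $T_j$, with product $\varpi$. By base change, the preimage of the piece has a model that is \'etale over the one given by $T'_0\cdots T'_m=\varpi$. These preimages are $G$-stable and cover $Y$.
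\end{proof}

\end{document}
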